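\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{COR}[THM]{Corollary}
\newtheorem*{THMA}{Theorem A}
\newtheorem*{THMB}{Theorem B}
\newtheorem*{CORC}{Corollary C}
\theoremstyle{definition}
\newtheorem{DEF}[THM]{Definition}
\newtheorem{EXP}[THM]{Example}
\newtheorem{RMK}[THM]{Remark}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}

\title{Smooth rigidity of Lagrangians in $\CP^n\times\CP^n$}
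\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Biran showed that a closed Lagrangian $L\subset\CP^n\times\CP^n$ with $H_1(L;\Z)=0$ has the mod $2$ cohomology ring of $\CP^n$. We prove that $L$ is always homeomorphic to $\CP^n$, and that it is diffeomorphic to $\CP^n$ if $n=3$ or if $n\ge4$ is even. For odd $n\ge 5$ we determine the smooth structure up to connected sum with a homotopy sphere. The same conclusions hold whenever $L$ bounds no non-constant holomorphic disc of area less than that of a line. The proof uses only discs of minimal area, which form a framed cobordism over the complement of $L$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In a few closed symplectic manifolds, Floer theory shows that all Lagrangians with small first homology have the cohomology of one standard example. Turning such a statement into a classification up to diffeomorphism requires control over at least two further pieces of data:
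\begin{enumerate}
\item The \emph{homotopy type} of the Lagrangian, including its fundamental group.
\item The \emph{normal invariant} of a homotopy equivalence to the standard example, which is the input to surgery theory.
\end{enumerate}
For homological uniqueness, see Seidel \cite{Se} and Biran \cite{Bi1,Bi2}. In the case of $\RP^n\subset\CP^n$, the question of uniqueness up to homeomorphism or diffeomorphism was raised by Biran--Cornea \cite[\S5.1]{BC}, and part (i) was settled by Konstantinov--Smith \cite{KS}.

This paper treats the corresponding problem for the antidiagonal $\{(z,\bar z)\}\subset\CP^n\times\CP^n$. Biran \cite[Thm.~I]{Bi1}, \cite[Thm.~C]{Bi2} proved that every Lagrangian in this product with $H_1(L;\Z)=0$ has the mod $2$ cohomology ring of $\CP^n$, and he pointed out that no example other than $\CP^n$ was known; cf.\ also Albers \cite[Ex.~5.14]{Al}. To our knowledge, the homeomorphism and diffeomorphism types of such Lagrangians have remained undetermined.

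Existing results on part (ii) mostly concern spheres, as in Abouzaid \cite{Ab} and Ekholm--Smith \cite{ES}, or exact Lagrangians. In particular, Abouzaid--\'Alvarez-Gavela--Courte--Kragh \cite{AACK} and Porcelli--Smith \cite{PS} show that the normal invariant of a nearby Lagrangian is $2$-torsion, and \cite[Cor.~2.20]{PS} draws consequences for $T^*\CP^4$. These methods rely on exactness, which fails in $\CP^n\times\CP^n$. We work instead at the lowest level of area, where discs cannot break and the only degeneration is the bubbling of a line. That degeneration is what carries the information we need.

All Lagrangians below are closed, connected and embedded, and both factors carry the same Fubini--Study form. We say that $L$ has \emph{no small discs} if every non-constant holomorphic disc with boundary on $L$ has at least the area of a line. This holds whenever $H_1(L;\Z)=0$ (Ex.~\ref{ex:h1}).

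\begin{THMA}
Let $n\ge2$, and let $L\subset\CP^n\times\CP^n$ be a Lagrangian with no small discs.
\begin{enumerate}
\item The first projection $L\to\CP^n$ is a homotopy equivalence \textup{(Thm.~\ref{thm:htpy})}.
\item Its normal invariant $\theta\in[\CP^n,G/O]$ is pulled back from the top cell, and satisfies $2\theta=0$ and $(n+1)\theta=0$ \textup{(Thm.~\ref{thm:normal})}.
\end{enumerate}
\end{THMA}

\begin{THMB}
Let $L$ be as in Theorem A, for instance any Lagrangian with $H_1(L;\Z)=0$. Then \textup{(Thm.~\ref{thm:class})}:
\begin{enumerate}
\item $L$ is homeomorphic to $\CP^n$.
\item If $n=3$, or if $n\ge4$ is even, then $L$ is diffeomorphic to $\CP^n$.
\item If $n\ge5$ is odd, then $L$ is diffeomorphic to $\CP^n\#\Sigma$, where $\Sigma$ is a homotopy sphere such that $\CP^n\#\Sigma\#\Sigma$ is diffeomorphic to $\CP^n$.
\end{enumerate}
\end{THMB}

Thus the topological problem is solved for all $n$, and the smooth problem for $n=3$ and all even $n\ge4$. We do not know whether $\Sigma$ can be removed for odd $n\ge5$, and we make no claim about the diffeomorphism type when $n=2$. Exotic smooth structures on $\CP^n$ are plentiful: by Hou--Kong--Xu \cite{HKX} they exist for a set of $n$ of density one, and these authors also exhibit one that has no Lagrangian embedding in $T^*\CP^n$. For even $n\ge4$ we exclude all of them.

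\begin{CORC}
Let $n\ge4$ be even. Every closed exact Lagrangian in $T^*\CP^n$ is diffeomorphic to $\CP^n$. In particular, a closed manifold whose cotangent bundle is symplectomorphic to $T^*\CP^n$ is diffeomorphic to $\CP^n$ \textup{(Cor.~\ref{cor:cot})}.
\end{CORC}

Several ingredients of the proof have precedents. The use of a moduli space as a cobordism goes back to Donaldson \cite{Do}, and for Lagrangians to \cite{Ab}. We replace $L$ by a torus bundle over it inside a vector space, as in Biran's circle bundle construction \cite{Bi2}. Discs on this bundle are the quasimaps of Woodward \cite{Wo}, and in these terms a sphere bubble is an ordinary smooth disc, so no gluing analysis is needed. Transversality is handled by equivariant finite-dimensional reduction, in the manner of Bauer--Furuta \cite{BF}.

\subsection*{Outline} The argument proceeds as follows.
\begin{enumerate}
\item In \S\ref{sec:gen} we lift $L$ to a Lagrangian $\Gamma\subset\C^{2n+2}$, and build finite-dimensional models for its discs of minimal area (Prop.~\ref{prop:model}).
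\item In \S\ref{ssec:htpy} we use these discs to determine the homotopy type of $L$.
\item In \S\ref{ssec:index} we show that the models are equivariantly framed (Thm.~\ref{thm:frame}).
\item In \S\ref{ssec:cob} we obtain a framed cobordism from $\CP^n\times L$ to $L\times\CP^n$, which is proper over the complement of a neighbourhood of $L$ (Thm.~\ref{thm:cob}).
\item In \S\ref{ssec:normal} we restrict the resulting relation to the two factors and to the antidiagonal, which proves Theorem A(ii). Theorem B and Corollary C follow in \S\ref{ssec:class}.
\end{enumerate}

\section{General construction}\label{sec:gen}

\subsection{Symplectic setup}
Fix $n\ge2$ and write $P=\CP^n$, with the Fubini--Study form normalized so that a line has area $\pi$. Let $h\in H^2(P;\Z)$ be the hyperplane class and $\iota:P\to P$ complex conjugation. Put $X=P\times P$. For a Lagrangian $L\subset X$, let $f_1,f_2:L\to P$ be the two projections. The closed unit disc is $D$, with coordinate $\zeta$. ``Holomorphic'' always refers to the standard complex structures.

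\begin{DEF}[No small discs]
A Lagrangian $L\subset X$ has \textbf{no small discs} if every non-constant holomorphic map $(D,\partial D)\to(X,L)$ has area at least $\pi$.
\end{DEF}

\begin{EXP}\label{ex:h1}
If $H_1(L;\Z)=0$, then $H_2(X)\to H_2(X,L)$ is onto. All discs therefore have area in $\pi\Z$, and $L$ has no small discs.
\end{EXP}

From now on $L$ has no small discs. We assume nothing about its topology or its Maslov class.

\begin{DEF}[The lift]
Let $V=\C^{n+1}\oplus\C^{n+1}$ and $N=\dim_\C V=2n+2$. The torus $T=T_1\times T_2$ acts on $V$ by scalar multiplication on the two summands. The product of unit spheres $\widehat X=S^{2n+1}\times S^{2n+1}$ is a principal $T$-bundle over $X$. The \textbf{lift} of $L$ is its preimage $\Gamma\subset\widehat X$. It is a closed, connected, $T$-invariant Lagrangian in $V$.
\end{DEF}

\begin{PROP}[Area bounds]\label{prop:area}
Let $F=(F_1,F_2):(D,\partial D)\to(V,\Gamma)$ be holomorphic.
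\begin{enumerate}
\item If $F$ is not constant, its area is at least $\pi$.
\item If $F$ has area $\pi$ and $F_1(0)=0$, then $F(\zeta)=(\zeta x_1,x_2)$ for some $x\in\Gamma$. The same holds with the two factors exchanged.
\end{enumerate}
\end{PROP}

\begin{proof}
Write $F_1=\sum_{j\ge0}b_j\zeta^j$. Then $\sum|b_j|^2=1$, since $|F_1|=1$ on $\partial D$, and the area of $F_1$ is $\pi\sum j|b_j|^2$. If $b_0=0$, this area is at least $\pi$, with equality only if $F_1$ is linear. This proves (ii). After a M\"obius transformation, it also proves (i) when $F_1$ or $F_2$ has a zero.

Otherwise $F$ projects to a holomorphic disc $u$ in $(X,L)$. Let $\alpha$ be the radial Liouville form on $\C^{n+1}$. The Fubini--Study form pulls back to $d(\alpha/|z|^2)$ on $\C^{n+1}\setminus0$, so $u$ and $F$ have the same area by Stokes' theorem. Now (i) follows from the hypothesis on $L$.
\end{proof}

\subsection{Discs of minimal area}
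We describe discs by their boundary loops, written as Fourier series
\[
\gamma(\zeta)=\sum_{j\in\Z}a_j\zeta^j,\qquad a_j=(a_j',a_j'')\in V .
\]

\begin{DEF}[Loops and discs]
The two families of \textbf{orbit loops} are
\[
\cO_1=\{\zeta\mapsto(\zeta x_1,x_2):x\in\Gamma\},\qquad
\cO_2=\{\zeta\mapsto(x_1,\zeta x_2):x\in\Gamma\}.
\]
Let $\cL$ be the component of the Hilbert manifold $W^{1,2}(S^1,\Gamma)$ that contains $\cO_1$. Let $\cM\subset\cL$ consist of the loops with $a_j=0$ for all $j<0$. The torus $\widehat T=T\times S^1$ acts continuously on $\cL$, by the diffeomorphisms
\[
((t,\lambda)\cdot\gamma)(\zeta)=t\,\gamma(\lambda^{-1}\zeta),
\]
and it preserves $\cM$.
\end{DEF}

By elliptic regularity, each $\gamma\in\cM$ is the boundary of a smooth holomorphic disc $F$, and $F(0)=a_0$. Its area is $\pi$, because the Liouville form is closed on $\Gamma$. Along the loop $(\zeta x_1,x_2)$, the tangent spaces of $\Gamma$ are
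\begin{equation}\label{eq:tang}
\mathrm{diag}(\zeta,1)\cdot T_x\Gamma .
\end{equation}
Hence every loop in $\cL$ has Maslov index $2(n+1)=N$.

\begin{PROP}[Compactness]\label{prop:cpt}
Every sequence in $\cM$ has a subsequence of one of two kinds:
\begin{enumerate}
\item It converges in $\cM$.
\item Its discs converge to a constant $x\in\Gamma$, locally uniformly on $D\setminus\{b\}$, for some $b\in\partial D$.
\end{enumerate}
\end{PROP}

\begin{proof}
The discs lie in a fixed ball, by the maximum principle. There are no holomorphic spheres in $V$, and by Prop.~\ref{prop:area} a stable limit has only one non-constant disc. By Gromov compactness \cite{Fr}, a subsequence therefore has the form $G_k\circ m_k$, where the $G_k$ converge smoothly and $m_k\in\mathrm{Aut}(D)$. After passing to a further subsequence, either the $m_k$ converge in $\mathrm{Aut}(D)$, or they converge to a constant in $\partial D$ away from one boundary point.
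\end{proof}

\begin{PROP}[Deformations of orbit loops]\label{prop:reg}
Let $\gamma\in\cO_1$, and let $\xi=(\xi_1,\xi_2)$ be a $W^{1,2}$ section of $\gamma^*T\Gamma$ that extends holomorphically over $D$ with $\xi_1(0)=0$. Then $\xi$ is tangent to $\cO_1$. The same holds with the two factors exchanged.
\end{PROP}

\begin{proof}
The map $(\xi_1/\zeta,\xi_2)$ is holomorphic. By \eqref{eq:tang}, its boundary values lie in the fixed totally real subspace $T_x\Gamma$. It is therefore constant.
\end{proof}

\subsection{Finite-dimensional models}
The space $\cM$ need not be cut out transversely, so we embed its compact subsets in larger manifolds.

\begin{DEF}[Riemann--Hilbert operators]
Let $\Pi$ be the projection of $W^{1,2}(S^1,V)$ onto the closed span $\mathbb H$ of the Fourier modes $j\le0$. Let $A_d\subset\mathbb H$ be the span of the modes $-d\le j\le0$, which is a representation of $\widehat T$. For a totally real subbundle $\Lambda\subset\Gamma\times V$ of real rank $N$ and a loop $\gamma\in\cL$, let
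\[
\Pi_{\gamma,\Lambda}:W^{1,2}(\gamma^*\Lambda)\to\mathbb H
\]
be the restriction of $\Pi$.
\end{DEF}

This is the boundary form of the operator $\xi\mapsto(\bar\partial\xi,\xi(0))$ on the disc, with boundary condition $\gamma^*\Lambda$. By the Riemann--Roch theorem \cite[App.~C]{MS}, it is Fredholm of real index $(N+\mu)-2N$, where $\mu$ is the Maslov index of $\gamma^*\Lambda$. The index is thus \emph{zero} whenever $\Lambda$ is homotopic to $T\Gamma$. Note that $\Pi_{\gamma,T\Gamma}$ is the derivative at $\gamma$ of the map $\Pi:\cL\to\mathbb H$.

\begin{PROP}[Finite-dimensional models]\label{prop:model}
Let $K\subset\cM$ be compact. Let $\Lambda^r$, $r\in[0,1]$, be a path of $T$-invariant totally real subbundles with $\Lambda^0=T\Gamma$, possibly the constant path. There are an integer $d$ and a $\widehat T$-invariant open set $\mathcal U\subset\cL$ containing $K$ such that:
\begin{enumerate}
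\item $\operatorname{im}\Pi_{\gamma,\Lambda^r}+A_d=\mathbb H$ for all $\gamma\in\mathcal U$ and all $r$.
\item $\cT=\mathcal U\cap\Pi^{-1}(A_d)$ is a smooth manifold of dimension $\dim_\R A_d$. It contains $K$, and $\widehat T$ acts smoothly on it.
\item If $\Gamma$ is spin, then $\cT$ is orientable.
\end{enumerate}
\end{PROP}

\begin{proof}
The union of the $A_d$ is dense in $\mathbb H$, and our operators are Fredholm. So the equality in (i) holds at any given $(\gamma,r)$ once $d$ is large. It is an open condition, so one $d$ works on all of $K\times[0,1]$. Let $\mathcal U$ be the set of all $\gamma$ at which it holds for every $r$. This set is open and invariant.

The implicit function theorem shows that $\cT$ is a manifold of the stated dimension. The action on $\cT$ is continuous and by diffeomorphisms, and any such action of a Lie group is smooth \cite[Ch.~V]{MZ}. Finally, $\det T\cT$ is isomorphic to the determinant line of the family $\Pi_{\gamma,T\Gamma}$, and determinant lines of Cauchy--Riemann operators with spin boundary conditions are orientable \cite[\S8.1]{FOOO}.
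\end{proof}

We call $\cT$ a \textbf{model} around $K$. Inside it, $\cM\cap\cT$ is given by the equations $a_{-d}=\dots=a_{-1}=0$.

\begin{PROP}[Perturbation]\label{prop:pert}
Let $\phi$ be a smooth section of a vector bundle over a manifold with boundary $E$, such that $\phi|_{\partial E}$ is transverse to zero. Let $E_0\subset E$ be closed, with $E_0\cap\phi^{-1}(0)$ compact. Then there is a section $\phi'$, transverse to zero and equal to $\phi$ on $\partial E$, with $E_0\cap\phi'^{-1}(0)$ compact.
\end{PROP}

\begin{proof}
Choose a relatively compact open neighbourhood $O$ of $E_0\cap\phi^{-1}(0)$. Any section close enough to $\phi$ in the strong topology has no zeros on the closed set $E_0\setminus O$. By the relative transversality theorem, such a section can be chosen transverse to zero and equal to $\phi$ on $\partial E$.
\end{proof}

\section{Applications to the topology of the Lagrangian}

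\subsection{The homotopy type}\label{ssec:htpy}
Let $S=\Gamma/T_2$. This closed connected $(2n+1)$-manifold is the pullback of the Hopf bundle along $f_1$. We show that it is a homotopy sphere by decomposing its diagonal, in the spirit of Bloch--Srinivas \cite{BS}.

\begin{THM}[Homotopy type]\label{thm:htpy}
The maps $f_1,f_2:L\to P$ are homotopy equivalences, and $f_2\simeq\iota\circ f_1$.
\end{THM}

\begin{proof}
\emph{Step 1: a cobordism.} Let $p$ be a regular value of the first projection $S\to S^{2n+1}$, and let $C\subset S$ be its finite preimage. Let $\sigma:S\to S$ be the action of $-1\in T_1$, which is isotopic to the identity. Choose a union $B$ of small open balls centred at the points of $C$, such that these balls and their images under $\sigma$ have disjoint closures. Put $S_0=S\setminus B$. Evaluation of loops at $\zeta=\pm1$ gives homotopic $T_2$-invariant maps $e_\pm:\cL\to S$. Write $e=(e_+,e_-)$.

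We claim that the set
\[
K_0=\{\gamma\in\cM:\ a_0'\in[0,\infty)\cdot p,\ \ e(\gamma)\in S_0\times S_0\}
\]
is compact. It is closed in $\cM$. If a sequence in it degenerated to a constant $x$ as in Prop.~\ref{prop:cpt}(ii), then $x_1=p$, so the image of $x$ in $S$ would lie in $C$. At least one of $e_\pm$ would converge to this image, which is impossible.

Take a model $\cT$ around $K_0\cup\cO_1$, and consider the $T_2$-equivariant map
\[
\cT\times[0,\infty)\to V^{d}\oplus\C^{n+1},\qquad
(\gamma,s)\mapsto(a_{-d},\dots,a_{-1},\,a_0'-sp).
\]
The target has dimension $\dim\cT-N$. On the boundary $s=0$ the zero set is $\cO_1$, by Prop.~\ref{prop:area}(ii). The restriction to the boundary is transverse to zero, since by Prop.~\ref{prop:reg} its derivative has an $N$-dimensional kernel along $\cO_1$.

The circle $T_2$ acts freely, so we may pass to the quotient and apply Prop.~\ref{prop:pert} with $E_0=e^{-1}(S_0\times S_0)$. We obtain a $(2n+2)$-manifold $R$ with $\partial R=\cO_1/T_2\cong S$, and a map $e:R\to S\times S$, such that:
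\begin{itemize}
\item $e|_{\partial R}$ is the graph of $\sigma$;
\item $e^{-1}(S_0\times S_0)$ is compact;
\item $e_+$ is homotopic to $e_-$.
\end{itemize}
If $\Gamma$ is spin then $R$ is orientable, by Prop.~\ref{prop:model}(iii) and because it is cut out by a section of a complex vector bundle.

\emph{Step 2: homology.} Let $\F=\F_2$, or let $\F$ be any field if $S$ and $R$ are orientable. Over the interior of $S_0\times S_0$, the manifold $R$ is a proper null-cobordism of the graph of $\sigma$. Hence the Poincar\'e dual of the diagonal of $S$ restricts to zero in $H^{2n+1}(S_0\times S_0;\F)$. This class is $\sum\pm b_i\times b_i^\vee$, for dual bases of $H^*(S;\F)$. Restriction $H^j(S)\to H^j(S_0)$ is injective for $j\le2n$. It follows that
\begin{equation}\label{eq:vanish}
H^j(S;\F)=0\qquad(1\le j\le2n).
\end{equation}
The case $\F=\F_2$ shows that $S$ is spin. So is $\Gamma$, being a principal circle bundle over $S$. Thus $R$ is orientable, \eqref{eq:vanish} holds for every field, and $S$ is an integral homology sphere.

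\emph{Step 3: the fundamental group.} Any free homotopy class in $S$ is represented by an embedded circle $c$ that avoids $\bar B\cup\sigma\bar B$ and is transverse to $e_+$. Enlarge the balls slightly and generically, to a union $B'$ whose closure still avoids $\sigma c$. Then
\[
e_+^{-1}(c)\cap e_-^{-1}(S\setminus B')\subset R
\]
is a compact orientable surface. One of its boundary circles lies in $\partial R$, and $e_+$ maps it diffeomorphically to $c$. The remaining boundary circles therefore map to $c$ with degrees $d_i$ satisfying $\sum d_i=\pm1$. The map $e_-$ sends each of them into a closed ball. Since $e_+\simeq e_-$, each $c^{d_i}$ is null-homotopic, and hence so is $c$.

\emph{Step 4: conclusion.} Now $L=S/T_1$ is simply connected, and the Gysin sequence gives $H^*(L;\Z)=\Z[x]/(x^{n+1})$ with $x=f_1^*h$. By Whitehead's theorem $f_1$ is a homotopy equivalence. By symmetry, so is $f_2$. Since $L$ is Lagrangian and $H^2(L;\Z)$ is torsion-free, we have $f_2^*h=-f_1^*h$. Maps from a $2n$-complex to $P$ are classified by the pullback of $h$, so $f_2\simeq\iota\circ f_1$.
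\end{proof}

\begin{RMK}
For monotone Lagrangians, arguments of this kind are usually run through Floer homology with local coefficients, cf.\ Damian \cite{Da} and \cite{KS}. The direct proof above does not need monotonicity.
\end{RMK}

\begin{COR}[The phase function]\label{cor:phase}
There is a smooth map $\vartheta:\Gamma\to S^1$ with $\vartheta(tx)=t_1t_2\,\vartheta(x)$ for all $t\in T$. A loop $\gamma$ lies in $\cL$ if and only if $\vartheta\circ\gamma$ has degree one. In particular $\cO_2\subset\cM$.
\end{COR}

\begin{proof}
The line bundle over $L$ associated with the character $t_1t_2$ is trivial, because $f_1^*h+f_2^*h=0$. A trivialization gives $\vartheta$. Together with the projection to $S$, it identifies $\Gamma$ with $S\times S^1$, and $S$ is simply connected.
\end{proof}

\subsection{Index theory}\label{ssec:index}
We deform the boundary condition $T\Gamma$ to one for which all the Riemann--Hilbert operators are invertible.

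\begin{DEF}[The linear boundary condition]
For $x\in\Gamma$ put
\[
\Lambda^{\rm lin}_x=\{(v,\vartheta(x)\bar v):v\in\C^{n+1}\}\subset V .
\]
This is a totally real subbundle of rank $N$, and it is $T$-invariant by Cor.~\ref{cor:phase}.
\end{DEF}

\begin{PROP}\label{prop:gauss}
There is a path of $T$-invariant totally real subbundles from $T\Gamma$ to $\Lambda^{\rm lin}$.
\end{PROP}

\begin{proof}
Both bundles descend to real forms of the complex bundle $\mathcal V=\Gamma\times_TV$ over $L$. By the Euler sequence,
\[
T\Gamma/T\cong TL\oplus\R^2,\qquad \Lambda^{\rm lin}/T\cong f_1^*TP\oplus\R^2 .
\]
Their difference $\epsilon\in\widetilde{KO}(L)\cong\widetilde{KO}(P)$ has trivial complexification, so $2\epsilon=0$. We claim that $\epsilon=0$.

By \cite{Fu}, the group $\widetilde{KO}(P)$ is torsion-free unless $n\equiv1\pmod4$. In that remaining case its torsion subgroup is $\Z/2$, pulled back from the top cell, and the Adams operation $\psi^3$ acts trivially on this subgroup. Since $f_1$ is a homotopy equivalence, the stable spherical fibration of $\epsilon$ is trivial \cite{At}. After localizing at $2$, the kernel of the $J$-homomorphism is the image of $\psi^3-1$ \cite[Ch.~5]{MM}, so $\epsilon=(\psi^3-1)w$ for some $w$. The operator $\psi^3-1$ is rationally injective on $\widetilde{KO}(P)$. Hence $w$ is torsion, and $\epsilon=0$.

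The two real forms have rank $2n+2>\dim L$, so they are isomorphic. An isomorphism complexifies to an automorphism of $\mathcal V$ that carries the first to the second. The obstructions to deforming this automorphism to the identity lie in $H^j(L;\pi_jGL_N(\C))$ for $j\le2n$. These groups vanish: the coefficients are zero for even $j$, and $L$ has no cohomology in odd degrees. Applying the deformation to $T\Gamma$ gives the path.
\end{proof}

\begin{PROP}\label{prop:inv}
The operator $\Pi_{\gamma,\Lambda^{\rm lin}}$ is invertible for every $\gamma\in\cL$.
\end{PROP}

\begin{proof}
Its index is zero by Prop.~\ref{prop:gauss}, so it suffices to show that it is injective. Write $\vartheta\circ\gamma=\zeta e^{i\psi}$ with $\psi\in W^{1,2}(S^1,\R)$. Let $k$ be a holomorphic function on $D$ with $W^{1,2}$ boundary values and $\operatorname{Im}k=\psi$ on $\partial D$. An element $(v,w)$ of the kernel extends holomorphically over $D$ and vanishes at $0$. It satisfies $w=\zeta e^{i\psi}\bar v$ on $\partial D$. The function
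\[
\zeta^{-1}e^{-k}\sum_{j=0}^nv_jw_j
\]
is then holomorphic, vanishes at $0$, and has boundary values $e^{-\operatorname{Re}k}|v|^2$. The mean value property forces $v=0$, and hence $w=0$.
\end{proof}

\begin{THM}[Equivariant framing]\label{thm:frame}
Around any compact $K\subset\cM$ there is a model $\cT$ with an isomorphism of $\widehat T$-vector bundles $T\cT\cong\cT\times A_d$.
\end{THM}

\begin{proof}
Apply Prop.~\ref{prop:model} to the path of Prop.~\ref{prop:gauss}. By part (i) of that proposition, the spaces $\Pi_{\gamma,\Lambda^r}^{-1}(A_d)$ form a $\widehat T$-vector bundle over $\cT\times[0,1]$. Its restrictions to the two ends are equivariantly isomorphic, as $\widehat T$ is compact. At $r=0$ it is $T\cT$. At $r=1$, the map $\Pi$ identifies it with $\cT\times A_d$, by Prop.~\ref{prop:inv}.
\end{proof}

\subsection{A framed cobordism over the complement}\label{ssec:cob}
Let $Y\subset X$ be the complement of an open tubular neighbourhood of $L$. Consider the two homotopy equivalences
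\[
g_1=\id\times f_2:P\times L\to X,\qquad g_2=f_1\times\id:L\times P\to X .
\]

\begin{THM}[The cobordism]\label{thm:cob}
There are a smooth $(4n+1)$-manifold $W$, possibly non-compact, and a smooth map $\rho:W\to X$, such that:
\begin{enumerate}
\item $\partial W=(P\times L)\sqcup(L\times P)$, and $\rho|_{\partial W}=g_1\sqcup g_2$.
\item $\rho^{-1}(Y)$ is compact.
\item $TW$ is stably isomorphic to $\rho^*TX\oplus\R$.
\end{enumerate}
\end{THM}

Informally, $W$ consists of discs of area $\pi$ in $(X,L)$ with one interior marked point, and $\rho$ is evaluation at that point. On the boundary, the disc has become a line in one of the two factors.

\begin{proof}
Let $\widehat Y\subset\widehat X$ be the preimage of $Y$, and put
\[
Z=\{(s_1y_1,s_2y_2):y\in\widehat Y,\ s\in[0,1]^2\}\subset V .
\]
This set is compact and disjoint from $\Gamma$. By Prop.~\ref{prop:cpt}, the set $K_1=\{\gamma\in\cM:a_0\in Z\}$ is therefore compact. Let $\cT$ be a framed model around $K_1\cup\cO_1\cup\cO_2$, as in Thm.~\ref{thm:frame}.

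Let $Q=[0,\infty)^2\setminus\{0\}$, a surface whose boundary consists of two open rays. Let $\widehat T$ act on $\widehat X$ through $T$, and trivially on $Q$. Its action on $\cT\times\widehat X\times Q$ is free. Indeed, an element $(t,\lambda)$ of a stabilizer has $t=1$, and a loop on which $\vartheta$ has degree one is invariant under no non-trivial rotation. So
\[
E=(\cT\times\widehat X\times Q)/\widehat T
\]
is a manifold with boundary, and it has a map $\rho:E\to X$ given by $[\gamma,y,s]\mapsto[y]$. Let $\mathcal A\to E$ be the vector bundle associated with $A_d$. The framing of $\cT$ gives
\begin{equation}\label{eq:TE}
TE\oplus\R^3\cong\mathcal A\oplus\rho^*TX\oplus\R^4 .
\end{equation}
The equivariant map
\[
\Phi(\gamma,y,s)=\Pi\gamma-(s_1y_1,s_2y_2)\in A_d
\]
defines a section $\phi$ of $\mathcal A$. It vanishes exactly when $\gamma\in\cM$ and $a_0=(s_1y_1,s_2y_2)$.

\emph{Compactness over $Y$.} At a zero we have $s=(|a_0'|,|a_0''|)\in[0,1]^2$. Moreover $a_0\ne0$ on all of $\cM$, by Prop.~\ref{prop:area}(ii). So the zeros of $\Phi$ with $y\in\widehat Y$ are precisely the solutions of $a_0=(s_1y_1,s_2y_2)$ in $K_1\times\widehat Y\times[0,1]^2$. They form a compact set.

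\emph{The boundary.} Consider the face $s_1=0$. By Prop.~\ref{prop:area}(ii), the zeros of $\Phi$ on it are given by
\[
\gamma=(\zeta x_1,x_2),\qquad y_2=x_2,\qquad s_2=1,
\]
with $(x,y_1)\in\Gamma\times S^{2n+1}$ arbitrary. A vector $(\xi,\dot y,\dot s_2)$ tangent to the face at such a point lies in $\ker d\Phi$ only if $\Pi\xi=(0,\dot s_2y_2+\dot y_2)$. In that case $\xi$ is tangent to $\cO_1$ by Prop.~\ref{prop:reg}, and $\xi$ determines $(\dot y_2,\dot s_2)$. The kernel therefore has dimension at most $N+(2n+1)=4n+3$. The face has dimension $\dim A_d+4n+3$, so the restriction of $\Phi$ to it is transverse to zero.

An element $(t,\lambda)\in\widehat T$ acts on this zero set by
\[
(x_1,x_2,y_1)\mapsto(t_1\lambda^{-1}x_1,\ t_2x_2,\ t_1y_1).
\]
The quotient is thus $P\times L$, with coordinates $([y_1],[x])$, and $\rho$ restricts to $g_1$ on it. In the same way, the face $s_2=0$ contributes $L\times P$ and the map $g_2$.

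Now apply Prop.~\ref{prop:pert} with $E_0=\rho^{-1}(Y)$, and put $W=\phi'^{-1}(0)$. This gives (i) and (ii). The normal bundle of $W$ in $E$ is $\mathcal A$, so \eqref{eq:TE} gives (iii).
\end{proof}

\subsection{The normal invariant}\label{ssec:normal}
A homotopy equivalence $g:M'\to M$ of closed smooth manifolds has a \textbf{normal invariant} $\eta(g)$ in the abelian group $[M,G/O]$. It depends only on the homotopy class of $g$. We use the following standard properties, cf.\ \cite{Br}, \cite[Ch.~2]{MM} and \cite[\S2]{MTW}.
\begin{enumerate}
\item One has $\eta(g\times\id)=\pr_M^*\eta(g)$. If $\varphi$ is a diffeomorphism of $M$, then $\eta(\varphi\circ g)=(\varphi^{-1})^*\eta(g)$.
\item A stable isomorphism $TM'\cong g^*TM$ yields, by the Pontryagin--Thom construction, a class in $[M,\Omega^\infty S^\infty]$. It takes values in the space $G$ of components of degree $\pm1$. Its image in $[M,G/O]$ is $\eta(g)$, whichever stable isomorphism is used.
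\item Suppose that $M$ is simply connected, of even dimension at least $6$. Then two homotopy equivalences to $M$ with the same normal invariant differ, up to homotopy, by a diffeomorphism of their domains. This is the surgery exact sequence together with $L_{\rm odd}(\Z)=0$.
\end{enumerate}
Let $q:P\to S^{2n}$ be the collapse onto the top cell.

\begin{THM}[Relations on the normal invariant]\label{thm:normal}
Let $\theta=\eta(f_1)\in[P,G/O]$. Then $\theta=q^*\kappa$ for some $\kappa\in\pi_{2n}(G/O)$, and
\[
2\theta=0,\qquad(n+1)\theta=0 .
\]
In particular, $\theta=0$ if $n$ is even.
\end{THM}

\begin{proof}
Restrict the stable isomorphism of Thm.~\ref{thm:cob}(iii) to the two components of $\partial W$, using the inward normal on one and the outward normal on the other. We obtain Pontryagin--Thom classes for $g_1$ and $g_2$, each defined on all of $X$. Over the interior of $Y$, the manifold $W$ is a proper framed cobordism between them, so the two classes agree on $Y$. By property (ii), so do $\eta(g_1)$ and $\eta(g_2)$. By property (i) and Thm.~\ref{thm:htpy}, this says that
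\[
\delta=\pr_1^*\theta-\pr_2^*\iota^*\theta\in[X,G/O]
\]
restricts to zero on $Y$. Hence $\delta$ is pulled back from a class $\tilde\delta\in[X/Y,G/O]$.

The space $X/Y$ is the Thom space of the normal bundle of $L$. It is $(2n-1)$-connected, and $\pi_{2n}(X/Y)\cong\Z$ is generated by a fibre sphere. By Thm.~\ref{thm:htpy}, the inclusion of $L$ is homotopic to $(\id,\iota)\circ f_1$. So we may orient the normal bundle in such a way that its Thom class pulls back to
\[
U=\sum_{i=0}^nh_1^i(-h_2)^{n-i}\in H^{2n}(X;\Z),\qquad h_k=\pr_k^*h .
\]
Let $\kappa\in\pi_{2n}(G/O)$ be the restriction of $\tilde\delta$ to the oriented fibre sphere.

Suppose that $j:P\to X$ is a map with $j^*U=m\,h^n$. Since $\dim P=2n$, Hopf's theorem shows that the composite $P\to X\to X/Y$ is homotopic to $q$ followed by $m$ times the fibre sphere. Therefore
\[
j^*\delta=m\cdot q^*\kappa .
\]
We apply this to three maps, noting that constant maps to the connected space $G/O$ represent zero:
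\[
\begin{array}{l|c|c}
\qquad j & m & j^*\delta\\ \hline
(\id,\mathrm{const}) & 1 & \theta\\
(\mathrm{const},\iota) & 1 & -\theta\\
(\id,\iota) & n+1 & 0
\end{array}
\]
The first row gives $\theta=q^*\kappa$. The second then gives $2\theta=0$, and the third gives $(n+1)\theta=0$.
\end{proof}

\subsection{Classification, and cotangent bundles}\label{ssec:class}

\begin{THM}[Classification]\label{thm:class}
The manifold $L$ is homeomorphic to $P$. If $n\ge3$, it is diffeomorphic to $P\#\Sigma$, for a homotopy sphere $\Sigma$ such that $P\#\Sigma\#\Sigma$ is diffeomorphic to $P$. If $n=3$ or if $n\ge4$ is even, then $f_1$ is homotopic to a diffeomorphism.
\end{THM}

\begin{proof}
If $n=2$, then $L$ is a smooth manifold homotopy equivalent to $\CP^2$. It is homeomorphic to $\CP^2$ by Freedman's theorem \cite{Fre}.

Let $n\ge3$. Represent $\kappa$ by a degree-one normal map $\Sigma\to S^{2n}$. Then $q^*\kappa$ is represented by $P\#\Sigma\to P$, which has the same surgery obstruction. This obstruction vanishes, because $q^*\kappa$ is the normal invariant of the homotopy equivalence $f_1$. So we may take $\Sigma$ to be a homotopy sphere \cite{KM}. By property (iii), $L$ is diffeomorphic to $P\#\Sigma$, and hence is homeomorphic to $P$.

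The homotopy equivalence $P\#\Sigma\#\Sigma\to P$ has normal invariant $2\theta=0$, so its domain is diffeomorphic to $P$. Finally, $\theta=0$ if $n$ is even, by Thm.~\ref{thm:normal}. The same holds if $n=3$, since there are no exotic $6$-spheres \cite{KM}. In both cases, property (iii) applied to $f_1$ and $\id_P$ gives the last assertion.
\end{proof}

\begin{COR}[Cotangent bundles]\label{cor:cot}
If $n\ge4$ is even, every closed exact Lagrangian in $T^*P$ is diffeomorphic to $P$. So is every closed manifold $M$ with $T^*M$ symplectomorphic to $T^*P$.
\end{COR}

\begin{proof}
A closed exact Lagrangian in $T^*P$ is homotopy equivalent to $P$ \cite{AK}, so it is simply connected. In the second statement, the zero section of $T^*M$ is likewise a simply connected Lagrangian in $T^*P$. After scaling the fibres, either one lies in a Weinstein neighbourhood of the antidiagonal in $X$. Now apply Ex.~\ref{ex:h1} and Thm.~\ref{thm:class}.
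\end{proof}

\begin{EXP}
Let $\Sigma^8$ be the exotic $8$-sphere. The manifold $M=\CP^4\#\Sigma^8$ is homeomorphic to $\CP^4$ and has the same tangent bundle. By the Gromov--Lees $h$-principle, it has a Lagrangian immersion in $\CP^4\times\CP^4$ homotopic to the antidiagonal. It is not diffeomorphic to $\CP^4$, by Kawakubo \cite{Ka}. Hence it has no Lagrangian embedding in $\CP^4\times\CP^4$.
\end{EXP}

\begin{RMK}[Further directions]
Three questions are left open.
\begin{enumerate}
\item For odd $n$, the relation $(n+1)\theta=0$ follows from $2\theta=0$, and a class of order at most two on the top cell survives. We expect that it also vanishes.
\item We have not addressed whether $L$ is isotopic to the antidiagonal, either smoothly or through Lagrangians.
\item For Lagrangians in $\CP^n$ modelled on $\RP^n$, the orbit discs have twice the minimal area. Discs in their class can break, so the analogue of Thm.~\ref{thm:cob} would have further boundary components.
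\end{enumerate}
\end{RMK}

\end{document}
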